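\documentclass[a4paper,10pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newenvironment{proof}{\par\noindent{\bf[Proof]}}{$\blacksquare$\par\vspace{0.5\baselineskip}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}%
  {\baselineskip}{-0.2\parindent}{\normalfont\normalsize\upshape\bfseries}}
\makeatother

\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sw}{\operatorname{Sw}}

\title{Regular characters of $GL_n(O)$ and\\ representations of the Weil group}
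\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Throughout, $F$ is a non-Archimedean local field with ring of integers $O$, prime ideal $\p=\varpi O$ and residue field $\F$ of order $q$. We write $O_i=O/\p^i$ and
$$
 G=GL_n(F),\qquad K=GL_n(O),\qquad K_i=1+\varpi^iM_n(O),\qquad G_i=K/K_i .
$$
A bar over a matrix or a polynomial means reduction modulo $\p$. We fix an integer $r\geq1$ and put $l=\lceil r/2\rceil$, $l'=\lfloor r/2\rfloor$. We also fix a character $\psi$ of $F$ which is trivial on $\p^r$ but not on $\p^{r-1}$. All representations are smooth and complex.

For $r\geq2$, the characters of $K_l/K_r$ are the functions
$$
 \psi_\beta(1+Y)=\psi(\tr\beta Y),\qquad \beta\in M_n(O_{l'}).
$$
Following Hill \cite{Hill}, an irreducible representation of $G_r$ is called \emph{regular} if it contains some $\psi_\beta$ such that $\overline\beta$ has a cyclic vector. For $r=1$ the word will mean a constituent of the Gelfand--Graev representation. The set of regular representations of $G_r$ is denoted by $\Reg_n(r)$.

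Shintani \cite{Shintani} constructed those for which $\overline\beta$ has irreducible characteristic polynomial, and Hill constructed all of them for even $r$. For odd $r$, Takase \cite{Takase} reduced the construction to the vanishing of a Schur multiplier, by means of the Weil representation. The construction was completed by Krakovski, Onn and Singla \cite{KOS} in odd residue characteristic, and by Stasinski and Stevens \cite{SS} in general.

The motivation given in \cite{Takase} for this work is harmonic analysis on $G$. From that point of view the construction is a first step. One wants to know which irreducible representations of $G$ contain a given regular representation, how often they contain it, and what this means for their Langlands parameters. Casselman \cite{Casselman} determined the restrictions to $K$ for $n=2$. For larger $n$ there is a good theory of those special representations of $K$ which detect a single Bernstein component \cite{Paskunas,SZ}, but most regular representations are not of this kind. The full restriction is complicated already for $n=3$, where the multiplicities are unbounded \cite{OS}.

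In this paper we answer these questions for all regular representations. Let $\mathcal G_n(r)$ be the set of isomorphism classes of $n$-dimensional semisimple representations of the Weil group $W_F$ whose slopes are at most $r-1$. The slopes are the breaks for the upper ramification filtration. The results are the following.
\begin{enumerate}
\item A generic irreducible representation of $G$ of depth at most $r-1$ contains exactly one member of $\Reg_n(r)$, and contains it exactly once. The other irreducible representations of $G$ contain none (Theorem \ref{th:branching}). Through the local Langlands correspondence this defines a surjection
$$
 \tau_r:\mathcal G_n(r)\longrightarrow\Reg_n(r).
$$
\item The map $\tau_r$ carries a local constant $\varepsilon_r(\sigma\otimes\sigma'^\vee)$ of the tensor product to a finite sum attached to $\tau_r(\sigma)$ and $\tau_r(\sigma')$. These constants satisfy orthogonality relations. Two parameters give the same regular representation if and only if they have the same constants against every $\sigma'\in\mathcal G_n(r)$ (Theorems \ref{th:constant} and \ref{th:classification}). This is a Langlands classification of $\Reg_n(r)$.
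\item For $r\geq2$, let $P$ and $P'$ be the characteristic polynomials of the matrices $\beta,\beta'$ belonging to $\tau_r(\sigma)$ and $\tau_r(\sigma')$. Here the dimensions $n,m$ of $\sigma,\sigma'$ are arbitrary. All slopes of $\sigma\otimes\sigma'^\vee$ equal $r-1$ if and only if $\overline P$ and $\overline{P'}$ are coprime. In that case the resultant of $P$ and $P'$ governs the variation of the local constant under twisting. If $r$ is even, then
$$
 \varepsilon_r(\sigma\otimes\sigma'^\vee)
 =\theta\bigl(P'(\beta)\bigr)^{-1}\,\theta'\bigl((-1)^nP(\beta')\bigr)\,
  \psi(m\tr\beta-n\tr\beta'),
$$
where $\theta,\theta'$ are the characters of $O[\beta]^\times$, $O[\beta']^\times$ from which Hill builds the two regular representations (Theorem \ref{th:explicit}).
\end{enumerate}
The last formula is the classical one when $\sigma$ and $\sigma'$ are sums of characters. The point is that it holds for arbitrary parameters, including the wildly ramified primitive ones. Each of them behaves in this formula like a single character of a commutative $O$-algebra of rank $n$, which in general is not a maximal order. The formula also shows that, for even $r$, twists by characters of unramified extensions suffice to determine $\tau_r(\sigma)$ (Corollary \ref{cor:characters}).

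Let us say what was known before. For $r=1$, a correspondence of this kind is due to Macdonald \cite{Macdonald}. Its compatibility with constants of pairs was studied by Ye and Zelingher \cite{YZ}, and the corresponding finite sums appear in \cite{Nien}. Pa\v sk\=unas and Stevens \cite{PS} used Bessel functions to compute constants of certain pairs of supercuspidal representations. For twists by characters there are the non-abelian Gauss sums of Bushnell and Fr\"ohlich \cite{BF} and the variation formula of Deligne and Henniart \cite{DH}. Patel and Singla \cite{PaS} identified the regular representations with the constituents of the Gelfand--Graev representation of $G_r$.

The vectors that we use go back to Howe and Rodier \cite{Rodier,Baruch}, who approximate the Whittaker model by compact subgroups as $r\to\infty$. The descent in subsection \ref{subsec:descent} is modelled on their arguments and on \cite{MW}. Its categorical counterparts for loop groups are in the work of Raskin \cite{Raskin} and Yang \cite{Yang}. Hu and Nelson \cite{HN} use $\psi_\beta$-eigenvectors with regular $\beta$ as test vectors for Rankin--Selberg integrals. As far as we know, the three statements above have not been obtained before for $r\geq2$ and general $n$.

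The proofs rest on one observation. A regular representation has a vector on which a compact subgroup acts through a set of Hessenberg matrices, and a Hessenberg matrix has an obvious cyclic vector (section \ref{sec:hessenberg}). This controls the support of the associated Whittaker function. Multiplicity one follows (section \ref{sec:restriction}), and the Rankin--Selberg functional equation collapses to a finite sum (section \ref{sec:constants}). The sum is a matrix coefficient of a unitary operator, which gives the classification. It is evaluated by stationary phase in section \ref{sec:orbits}.

No assumption is made on $n$, on $q$ or on the characteristic of $F$. The closed formula in 3 and Corollary \ref{cor:characters} are proved for even $r$ only. The remaining assertions hold for both parities.

\section{Hessenberg matrices and Whittaker vectors}\label{sec:hessenberg}

\subsection{}
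Let $\fb$ and $\fn$ be the algebras of upper triangular and of strictly upper triangular matrices, and put $N=1+\fn(F)$. Let $e_1,\dots,e_n$ be the standard column vectors, and let $f$ be the matrix with $fe_i=e_{i+1}$ for $i<n$ and $fe_n=0$. Put
$$
 \fj=\fn(O)+\varpi^rM_n(O),\qquad J=1+\fj=(N\cap K)K_r .
$$
The formula $\psi(1+Y)=\psi(\tr fY)$ defines a character of $N$ and a character of $J$. The image of $J$ in $G_r$ is denoted by $N_r$. For the pairing $\psi(\tr XY)$ on $M_n(F)$ we have
$$
 \fn(F)^\perp=\fb(F),\qquad \fj^\perp=\fb(O)+\varpi^rM_n(O).
$$

For a matrix $X$ and a column $c$, let $C(X,c)$ be the matrix with columns $c,Xc,\dots,X^{n-1}c$. For a row $v$, let $C'(X,v)$ be the matrix with rows $vX^{n-1},\dots,vX,v$. If $X'=gXg^{-1}$, then
\begin{equation}\label{eq:krylov}
 g\,C(X,c)=C(X',gc),\qquad C'(X',v)\,g=C'(X,vg).
\end{equation}
Over any commutative ring, $C(X,e_1)$ and $C'(X,{}^te_n)$ are upper unipotent if $X\in f+\fb$. In particular both belong to $J$ if $X\in f+\fj^\perp$.

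The \emph{companion matrix} of a monic polynomial $P$ of degree $n$ is the matrix $\beta$ with characteristic polynomial $P$ and $\beta e_i=e_{i+1}$ for $i<n$. By \eqref{eq:krylov}, an element $X\in f+\fb$ with characteristic polynomial $P$ is equal to $u\beta u^{-1}$ for exactly one upper unipotent $u$, namely $u=C(X,e_1)$.

\begin{lemma}\label{lem:support}
\begin{enumerate}
\item If $u\in N$ and $\psi(uju^{-1})=\psi(j)$ for all $j\in J\cap u^{-1}Ju$, then $u\in K$.
\item Let $W$ be a function on $G$ such that $W(ugj)=\psi(u)\psi(j)W(g)$ for $u\in N$ and $j\in J$. Suppose that $W(g)\neq0$.
 \begin{enumerate}
 \item If ${}^te_ng\in{}^te_n+\varpi^rO^n$, then $g\in NJ$.
 \item If $g^{-1}e_1\in O^n$, then $\det g^{-1}\in O$. If in addition $\det g$ is a unit, then $g\in NK$.
 \end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
The hypothesis of 1 says that $f-u^{-1}fu$ belongs to
$$
 (\fj\cap u^{-1}\fj u)^\perp=\fj^\perp+u^{-1}\fj^\perp u .
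$$
Hence $X'=uXu^{-1}$ for some $X,X'\in f+\fj^\perp$. Since $ue_1=e_1$, we get $u=C(X',e_1)C(X,e_1)^{-1}\in K$.

In 2, the condition $W(g)\neq0$ forces $\psi(\tr fY)=\psi(\tr fg^{-1}Yg)$ for all $Y\in\fn(F)\cap g\fj g^{-1}$. As before, $X'=gXg^{-1}$ for some $X'\in f+\fb(F)$ and $X\in f+\fj^\perp$. Then \eqref{eq:krylov} gives
$$
 g\in N\cdot C'(X,{}^te_ng),\qquad g^{-1}\in C(X,g^{-1}e_1)\cdot N .
$$
As $X$ is integral, the first relation proves (a) and the second proves (b).
\end{proof}

\subsection{}
For a representation $\pi$ of a group containing $J$, let $\pi[J]$ be the subspace on which $J$ acts by $\psi$. The next proposition is part of the theorem of Patel and Singla \cite{PaS}. We include a short proof.

\begin{prop}\label{prop:whittaker}
An irreducible representation $\tau$ of $G_r$ is regular if and only if $\tau[J]\neq0$.
\end{prop}
\begin{proof}
For $r=1$ this is the definition, so let $r\geq2$. Decompose a non-zero vector of $\tau[J]$ into eigenvectors of $K_l$. Each character $\psi_X$ which occurs agrees with $\psi$ on $N\cap K_l$. So $X\in f+\fb(O_{l'})$, and $e_1$ is a cyclic vector of $\overline X$. Thus $\tau$ is regular.

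Conversely let $\tau$ be regular. It contains $\psi_\beta$ for a companion matrix $\beta$. Let $E$ be the $\psi_\beta$-eigenspace, which is stable under $K_{l'}$. We claim that $N\cap K_{l'}$ acts by $\psi$ on some non-zero $v\in E$. This is clear for even $r$.

For odd $r$, the representation $u\mapsto\psi(u)^{-1}\tau(u)$ of $N\cap K_{l'}$ on $E$ factors through the abelian group $(N\cap K_{l'})/(N\cap K_l)\cong\fn(\F)$. So it has an eigenvector. Applying $1+\varpi^{l'}Y\in K_{l'}$ to this vector multiplies its character by
$$
 1+\varpi^{l'}Z\longmapsto\psi\bigl(\varpi^{r-1}\tr((\beta Z-Z\beta)Y)\bigr).
$$
The map $Z\mapsto\overline\beta Z-Z\overline\beta$ is injective on $\fn(\F)$, since $Ze_1=0$ and $e_1$ is cyclic. Hence every character of $\fn(\F)$ has this form, and the claim follows.

Now sum $\psi(u)^{-1}\tau(u)v$ over $u\in(N\cap K)/(N\cap K_{l'})$. The terms are eigenvectors of $K_l$ for the distinct characters $\psi_{u\beta u^{-1}}$. So the sum is a non-zero element of $\tau[J]$.
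\end{proof}

\section{Regular characters in the representations of $GL_n(F)$}\label{sec:restriction}

In this section $\pi$ is an irreducible representation of $G$. The space $\pi_{N,\psi}$ of twisted coinvariants has dimension at most one \cite{GK}, and $\pi$ is called generic if it is non-zero.

\subsection{}
We begin with the upper bound.

\begin{prop}\label{prop:injective}
The natural map $\pi[J]\to\pi_{N,\psi}$ is injective.
\end{prop}
\begin{proof}
Let $e$ be the $J$-equivariant projection onto $\pi[J]$. By Lemma \ref{lem:support}, $e\,\pi(u)\,e=0$ for every $u\in N$ outside $K$. If $v\in\pi[J]$ has image zero in $\pi_{N,\psi}$, then
$$
 \int_{N'}\psi(u)^{-1}\pi(u)v\,du=0
$$
for some compact open subgroup $N'$ of $N$ containing $N\cap K$. Applying $e$, we obtain $\mathrm{vol}(N\cap K)\,v=0$.
\end{proof}

\subsection{}\label{subsec:descent}
For the lower bound we join $J$ to $N$ by a family of compact groups. Let $s\geq r-1$ be real and put $\delta=s-r+1$. For $Y\in M_n(F)$ put
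$$
 v_s(Y)=\min_{i,j}\bigl(\mathrm{ord}(Y_{ij})+\delta(j-i)\bigr),
$$
and let $\fa(c)=\{v_s\geq c\}$ and $\fa(c+)=\{v_s>c\}$. These lattices depend on $s$. They form the Moy--Prasad filtration at a point of the building of $G$, and $\fa(c)\fa(c')\subset\fa(c+c')$. Note that $f\in\fa(-\delta)$.

For $s>0$ put $H=1+\fa(s)$ and $H^+=1+\fa(s+)$. The characters of the abelian group $H/H^+$ are the functions $1+Y\mapsto\psi(\tr XY)$ with $X\in\fa(-\delta)/\fa(-\delta+)$. We use the following consequence of \cite[Th.~5.2]{MP}: if $\pi$ contains such a character and the depth of $\pi$ is less than $s$, then $X+\fa(-\delta+)$ contains a nilpotent matrix.

Now put
$$
 J_s=1+\bigl(\fn(F)\cap\fa(0)\bigr)+\fa(s+).
$$
This is a compact open subgroup, and $J_{r-1}=J$. The formula $\psi(1+Y)=\psi(\tr fY)$ defines a character of $J_s$, because $\tr(f\fn^2)=0$ and $\tr(f\fa(s+))\subset\p^r$. Let $\pi[J_s]$ be the corresponding eigenspace.

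\begin{prop}\label{prop:existence}
If $\pi$ is generic of depth at most $r-1$, then $\pi[J]\neq0$.
\end{prop}
\begin{proof}
Let $B^-$ be the group of lower triangular matrices. We have $J_s=(J_s\cap N)(J_s\cap B^-)$, and $\psi$ is trivial on the second factor, which shrinks to $1$ as $s\to\infty$. Take a Whittaker functional $\lambda$ and a vector $v$ with $\lambda(v)\neq0$. For large $s$ the group $J_s\cap B^-$ fixes $v$, so $\lambda$ has the same value on $v$ and on its projection to $\pi[J_s]$. Thus $\pi[J_s]\neq0$ for large $s$.

We have $J_{s+\epsilon}=J_s$ for small $\epsilon>0$. So there is a smallest $s\geq r-1$ with $\pi[J_s]\neq0$. Suppose that $s>r-1$, and use the notation $\fa(c),H,H^+$ for this $s$. Inspection of the entries shows that, for small $\epsilon>0$,
$$
 J_{s-\epsilon}=J^0H,\qquad\text{where }
 J^0=1+\bigl(\fn(F)\cap\fa(0+)\bigr)+\fa(s+).
$$
The group $J^0$ is normal in $J_s$. Let $E$ be the subspace of $\pi$ on which $J^0$ acts by $\psi$. It contains $\pi[J_s]$ and is stable under $J_s$. It is also stable under $H$, since $[H,J^0]\subset H^+$ and $\psi$ is trivial on $H^+$.

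Choose an eigenvector $w\in E$ of $H/H^+$, with character given by $X\in\fa(-\delta)$. Since $H\cap N\subset J^0$, we can take $X\in f+\fb(F)$. The depth of $\pi$ is less than $s$, so $X+\fa(-\delta+)$ contains a nilpotent matrix. Therefore $v_s(X^n)>-n\delta$.

Put $u=C(X,e_1)\in N$. Its $(i,j)$ entry is $(X^{j-1})_{i1}$, and $v_s(X^{j-1})\geq-(j-1)\delta$. Hence $u\in\fa(0)$, so that $u\in J_s$. Moreover
$$
 Xu-uf=X^n\,e_1{}^te_n,\qquad v_s(X^ne_1{}^te_n)>-n\delta+(n-1)\delta=-\delta .
$$
It follows that $u^{-1}Xu\in f+\fa(-\delta+)$. So $\pi(u^{-1})w$ is a vector of $E$ on which $H$ acts by $1+Y\mapsto\psi(\tr fY)$. It belongs to $\pi[J_{s-\epsilon}]$, contrary to the choice of $s$. Hence $s=r-1$.
\end{proof}

\subsection{}
We can now describe the regular part of every restriction to $K$.

\begin{thm}\label{th:branching}
Let $\pi$ be an irreducible representation of $GL_n(F)$. If $\pi$ is generic of depth at most $r-1$, then $\pi|_K$ contains exactly one member $\tau_r(\pi)$ of $\Reg_n(r)$, and its multiplicity is one. Otherwise $\pi|_K$ contains no member of $\Reg_n(r)$. Every $\tau\in\Reg_n(r)$ is of the form $\tau_r(\pi)$, and $\dim\tau[J]=1$.
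\end{thm}
\begin{proof}
If $\pi[J]\neq0$, then $\pi$ has a vector fixed by $K_r$, so its depth is at most $r-1$. By Propositions \ref{prop:injective} and \ref{prop:existence}, $\dim\pi[J]$ is therefore $1$ if $\pi$ is generic of depth at most $r-1$, and $0$ otherwise. On the other hand Proposition \ref{prop:whittaker} gives
$$
 \dim\pi[J]=\sum_{\tau\in\Reg_n(r)}\dim\mathrm{Hom}_K(\tau,\pi)\cdot\dim\tau[J],
$$
with every $\dim\tau[J]\geq1$. This proves the first two assertions. The compactly induced representation $\text{c-Ind}_K^G\tau$ is finitely generated, so it has an irreducible quotient $\pi$. This $\pi$ contains $\tau$, and the same formula shows that $\dim\tau[J]=1$.
\end{proof}

\begin{cor}
Let $\tau\in\Reg_n(r)$. The Hecke algebra $\mathrm{End}_G(\text{\rm c-Ind}_K^G\tau)$ is commutative. If $K$ is given volume one, then the set of tempered $\pi$ of depth at most $r-1$ with $\tau_r(\pi)=\tau$ has Plancherel measure $\dim\tau$.
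\end{cor}
\begin{proof}
The modules $\mathrm{Hom}_K(\tau,\pi)$, with $\pi$ irreducible, separate the elements of the Hecke algebra, and they have dimension at most one. For the second assertion, recall that tempered representations of $G$ are generic, and apply the Plancherel formula to the complex conjugate of the character of $\tau$, extended by zero to $G$.
\end{proof}

\section{Classification of the regular characters by local constants}\label{sec:constants}

\subsection{}
Let $\sigma$ be an $n$-dimensional semisimple representation of $W_F$. Under the local Langlands correspondence \cite{LRS,HT,Henniart}, its irreducible constituents define a supercuspidal support. Let $\pi(\sigma)$ be the unique generic irreducible representation with this support \cite{Zelevinsky}. Every generic irreducible representation is obtained in this way. The map $\sigma\mapsto\pi(\sigma)$ respects duals and twists by characters, and
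$$
 \gamma(s,\pi(\sigma)\times\pi(\sigma'),\psi)=\gamma(s,\sigma\otimes\sigma',\psi).
$$
The depth of $\pi(\sigma)$ is the largest slope of $\sigma$ \cite{ABPS}. So Theorem \ref{th:branching} gives a surjection
$$
 \tau_r:\mathcal G_n(r)\to\Reg_n(r),\qquad\tau_r(\sigma)=\tau_r(\pi(\sigma)).
$$

Let $V$ be a representation of $W_F$ with slopes at most $r-1$. We call $V$ \emph{pure} if all its slopes are equal to $r-1$, that is, if its Swan conductor is $\Sw(V)=(r-1)\dim V$. Recall that
$$
 \gamma(s,V,\psi)=\varepsilon(s,V,\psi)\,L(1-s,V^\vee)/L(s,V).
$$
Let $d_0$ be the dimension of the inertia invariants of $V$. The factor $\varepsilon(s,V,\psi)$ is a monomial in $q^{-s}$ of degree $\Sw(V)-(r-1)\dim V-d_0$, and $L(s,V)^{-1}$ is a polynomial in $q^{-s}$ of degree $d_0$. Also $L(1-s,V^\vee)\to1$ as $\mathrm{Re}\,s\to-\infty$. Therefore
$$
 \varepsilon_r(V)=\lim_{\mathrm{Re}\,s\to-\infty}\gamma(s,V,\psi)
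$$
exists, and it is non-zero exactly when $V$ is pure. It is multiplicative in direct sums and unchanged by unramified twists.

If $r\geq2$ and $V$ is pure, then $d_0=0$ and $\varepsilon_r(V)$ is the usual factor $\varepsilon(s,V,\psi)$, which does not depend on $s$. It has absolute value one, because every irreducible constituent of $V$ has a unitary unramified twist.

\subsection{}
For $\tau\in\Reg_n(r)$, take an invariant inner product and a unit vector $v\in\tau[J]$. The \emph{Bessel function} of $\tau$ is $B_\tau(k)=\langle\tau(k)v,v\rangle$. Let $\mathcal H$ be the space of functions on $G_r$ which transform by $\psi$ under $N_r$ on both sides. Give it the inner product defined by summation over $N_r\backslash G_r$. By Proposition \ref{prop:whittaker} and Theorem \ref{th:branching}, the $B_\tau$ form an orthogonal basis of $\mathcal H$. Schur's relations give
\begin{equation}\label{eq:norm}
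 \langle B_\tau,B_\tau\rangle=d/\dim\tau,\qquad d=(G_r:N_r).
\end{equation}
The function
$$
 \varphi(h)=\psi({}^te_nh^{-1}e_1)
$$
on $G_r$ is invariant under $N_r$ on both sides. For $\tau,\tau'\in\Reg_n(r)$ we put
\begin{equation}\label{eq:finite-sum}
 \varepsilon(\tau,\tau')=\omega_{\tau'}(-1)^{n-1}q^{-nr/2}
 \sum_{h\in N_r\backslash G_r}B_\tau(h)\overline{B_{\tau'}(h)}\,\varphi(h),
\end{equation}
where $\omega_{\tau'}$ is the central character of $\tau'$.

\begin{thm}\label{th:constant}
For all $\sigma,\sigma'\in\mathcal G_n(r)$ we have
$$
 \varepsilon_r(\sigma\otimes\sigma'^\vee)=\varepsilon\bigl(\tau_r(\sigma),\tau_r(\sigma')\bigr).
$$
\end{thm}
\begin{proof}
Put $\pi=\pi(\sigma)$, $\pi'=\pi(\sigma')^\vee$, $\tau=\tau_r(\sigma)$ and $\tau'=\tau_r(\sigma')$. Let $W$ and $W'$ belong to the Whittaker models of $\pi$ for $\psi$ and of $\pi'$ for $\psi^{-1}$. For a Schwartz function $\Phi$ on the space of rows, put
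$$
 Z(s,W,W',\Phi)=\int_{N\backslash G}W(g)W'(g)\Phi({}^te_ng)|\det g|^s\,dg .
$$
This converges for large $\mathrm{Re}\,s$ and is rational in $q^{-s}$. By \cite[Th.~2.7]{JPSS},
$$
 Z(1-s,\widetilde W,\widetilde W',\widehat\Phi)
 =\omega_{\pi'}(-1)^{n-1}\gamma(s,\pi\times\pi',\psi)\,Z(s,W,W',\Phi).
$$
Here $\widetilde W(g)=W(w\,{}^tg^{-1})$, with $w$ the antidiagonal permutation matrix, and $\widehat\Phi(y)=\int\Phi(x)\psi(x\,{}^ty)dx$ for the self-dual measure. We normalize $dg$ so that $N\backslash NJ$ has volume one.

Take for $W$ the element of $\pi[J]$ with $W(1)=1$. It exists by Propositions \ref{prop:injective} and \ref{prop:existence}. Its restriction to $K$ lies in $\mathcal H$ and generates $\tau$, so it is $B_\tau$. Define $W'$ in the same way with $\psi^{-1}$ in place of $\psi$. As $\pi'$ contains $\tau'^\vee$, we have $W'|_K=\overline{B_{\tau'}}$.

Let $\Phi$ be the characteristic function of ${}^te_n+\varpi^rO^n$. By part 2(a) of Lemma \ref{lem:support}, the integrand of $Z(s,W,W',\Phi)$ is the characteristic function of $NJ$. So $Z(s,W,W',\Phi)=1$.

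The function $\widehat\Phi$ is supported on $O^n$, where it equals $q^{-nr/2}\psi(y_n)$. The substitution $h=w\,{}^tg^{-1}$ turns ${}^te_ng$ into the transpose of $h^{-1}e_1$. Thus, for $\mathrm{Re}\,s$ sufficiently negative,
$$
 Z(1-s,\widetilde W,\widetilde W',\widehat\Phi)
 =q^{-nr/2}\int W(h)W'(h)\,\psi({}^te_nh^{-1}e_1)\,|\det h^{-1}|^{1-s}dh,
$$
the integral being over those $h\in N\backslash G$ with $h^{-1}e_1\in O^n$. By part 2(b) of Lemma \ref{lem:support}, this is a power series in $q^{s-1}$, and its constant term is the integral over $N\backslash NK$. Letting $\mathrm{Re}\,s\to-\infty$ gives the assertion.
\end{proof}

\begin{thm}\label{th:classification}
For $\tau_1,\tau_2\in\Reg_n(r)$ we have
\begin{equation}\label{eq:orthogonality}
 \sum_{\tau'\in\Reg_n(r)}\dim\tau'\cdot\varepsilon(\tau_1,\tau')\overline{\varepsilon(\tau_2,\tau')}
 =\begin{cases}q^{-nr}d^2/\dim\tau_1&\text{if }\tau_1=\tau_2,\\0&\text{otherwise.}\end{cases}
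\end{equation}
Call $\sigma_1,\sigma_2\in\mathcal G_n(r)$ equivalent if
$$
 \varepsilon_r(\sigma_1\otimes\sigma')=\varepsilon_r(\sigma_2\otimes\sigma')
 \quad\text{for all }\sigma'\in\mathcal G_n(r).
$$
Then $\tau_r$ induces a bijection from the set of equivalence classes onto $\Reg_n(r)$.
\end{thm}
\begin{proof}
Multiplication by $\varphi$ is a unitary operator on $\mathcal H$, and the sum in \eqref{eq:finite-sum} is $\langle\varphi B_\tau,B_{\tau'}\rangle$. By \eqref{eq:norm} and Parseval's identity, the left side of \eqref{eq:orthogonality} is
$$
 q^{-nr}d\,\langle\varphi B_{\tau_1},\varphi B_{\tau_2}\rangle
 =q^{-nr}d\,\langle B_{\tau_1},B_{\tau_2}\rangle .
$$
This proves \eqref{eq:orthogonality}. In particular $\tau$ is determined by the function $\tau'\mapsto\varepsilon(\tau,\tau')$. The second assertion now follows from Theorem \ref{th:constant} and the surjectivity of $\tau_r$.
\end{proof}

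In particular $\tau_r(\sigma)$ depends only on the restriction of $\sigma$ to the inertia group, since $\varepsilon_r$ does not see unramified twists of the constituents of $\sigma$.

\section{The orbit and the character attached to a parameter}\label{sec:orbits}

In this section $r\geq2$. We relate $\sigma$ to the data from which $\tau_r(\sigma)$ is constructed.

\subsection{}\label{subsec:data}
Let $\tau\in\Reg_n(r)$. The matrices $X$ such that $\tau$ contains $\psi_X$ form one conjugacy class in $M_n(O_{l'})$. It is determined by its characteristic polynomial $P_\tau\in O_{l'}[t]$, and every monic polynomial of degree $n$ occurs. A \emph{polynomial of} $\tau$ will mean a monic lift $P\in O[t]$ of $P_\tau$. Let $\beta$ be its companion matrix, and put $R=O[\beta]$ and $\overline R=R/\varpi R$.

We need two facts from the construction of $\tau$ \cite{Hill,SS}. First, its degree is
\begin{equation}\label{eq:degree}
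 \dim\tau=q^{(l-l')n(n-1)/2}\,\frac{|G_{l'}|}{|(R/\varpi^{l'}R)^\times|}
 =\frac{q^{n-nr}\,d}{|\overline R^{\times}|}.
\end{equation}
Second, if $r$ is even, the $\psi_\beta$-eigenspace of $\tau$ is a line. The group $R^\times$ acts on it by a character $\theta$, and $\tau=\Ind_{R^\times K_l}^K(\theta\psi_\beta)$. This is a bijection between the $\tau$ with polynomial $P$ and the characters $\theta$ of $R^\times$ which agree with $\psi_\beta$ on $1+\varpi^lR$.

For $\tau=\tau_r(\sigma)$ we also speak of a polynomial $P$ of $\sigma$ and, when $r$ is even, of the character $\theta$ of $(\sigma,P)$.

The restriction of $\Ind_J^{JK_l}\psi$ to $K_l$ is the sum of the $\psi_X$ with $X\in f+\fb(O_{l'})$. Each monic polynomial of degree $n$ over $O_{l'}$ is the characteristic polynomial of equally many such $X$. Since $\Ind_J^K\psi$ is the sum of all $\tau\in\Reg_n(r)$, each taken once, we get for every $P$
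\begin{equation}\label{eq:mass}
 \sum_{\tau\text{ with polynomial }P}\dim\tau=q^{-nl'}d .
\end{equation}

\begin{lemma}\label{lem:product}
If $P_1,P_2$ are polynomials of $\sigma_1,\sigma_2$, then $P=P_1P_2$ is a polynomial of $\sigma_1\oplus\sigma_2$. For even $r$, the characters satisfy
$$
 \theta(Q(\beta))=\theta_1(Q(\beta_1))\,\theta_2(Q(\beta_2))
$$
for all $Q\in O[t]$ such that $\overline Q$ is prime to $\overline P$.
\end{lemma}
\begin{proof}
Multiplication by $t$ on $O[t]/(P)$ has, in a suitable basis, a block upper triangular matrix $\beta_0$ with diagonal blocks $\beta_1,\beta_2$. It is conjugate to $\beta$ under $K$. Let $\mathcal P\subset K$ be the group of block upper triangular matrices. The restriction of $\pi(\sigma_1)\times\pi(\sigma_2)$ to $K$ contains $\Ind_{\mathcal P}^K(\tau_r(\sigma_1)\otimes\tau_r(\sigma_2))$.

Take eigenvectors $v_i\in\tau_r(\sigma_i)$ for $\psi_{\beta_i}$. The character $\psi_{\beta_0}$ restricts to $\psi_{\beta_1}\otimes\psi_{\beta_2}$ on $\mathcal P\cap K_l$. So the induced representation contains a $\psi_{\beta_0}$-eigenvector which is supported on $\mathcal PK_l$ and has value $v_1\otimes v_2$ at $1$. For even $r$, the element $Q(\beta_0)\in\mathcal P$ multiplies it by $\theta_1(Q(\beta_1))\theta_2(Q(\beta_2))$.

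Hence $\pi(\sigma_1)\times\pi(\sigma_2)$ contains a regular representation with the stated data. By Theorem \ref{th:branching} it occurs in a generic subquotient, and such a subquotient is $\pi(\sigma_1\oplus\sigma_2)$.
\end{proof}

\subsection{}
For monic polynomials $P,P'$ we put $\Res(P,P')=\det P'(\beta)$, where $\beta$ is the companion matrix of $P$. Characters of $F^\times$ are regarded as characters of $W_F$.

\begin{thm}\label{th:explicit}
Let $r\geq2$, and let $\sigma\in\mathcal G_n(r)$ and $\sigma'\in\mathcal G_m(r)$ have polynomials $P$ and $P'$.
\begin{enumerate}
\item $\sigma\otimes\sigma'^\vee$ is pure if and only if $\overline P$ and $\overline{P'}$ are coprime.
\item In this case, for every character $\eta$ of $F^\times$ which is trivial on $1+\p^{l'}$,
$$
 \varepsilon_r(\sigma\otimes\sigma'^\vee\otimes\eta)
 =\eta(\Res(P,P'))^{-1}\,\varepsilon_r(\sigma\otimes\sigma'^\vee).
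$$
\item If moreover $r$ is even, and $\theta,\theta'$ are the characters of $(\sigma,P)$, $(\sigma',P')$, then
$$
 \varepsilon_r(\sigma\otimes\sigma'^\vee)
 =\theta\bigl(P'(\beta)\bigr)^{-1}\,\theta'\bigl((-1)^nP(\beta')\bigr)\,
  \psi(m\tr\beta-n\tr\beta').
$$
\end{enumerate}
\end{thm}

We prove this for $m=n$ in the next two subsections, and deduce the general case in subsection \ref{subsec:unequal}.

\subsection{}\label{subsec:stationary}
Let $m=n$, and put $\tau=\tau_r(\sigma)$ and $\tau'=\tau_r(\sigma')$. Decompose the Bessel functions under right translation by $K_l$:
$$
 B_\tau=\sum_XB_X,\qquad B_{\tau'}=\sum_{X'}B'_{X'},\qquad B_X(hk)=\psi_X(k)B_X(h).
$$
Since $B_\tau$ transforms by $\psi$ under $N_r$ on the right, $X$ runs over the elements of $f+\fb(O_{l'})$ with characteristic polynomial $P_\tau$. The same holds for $X'$ and $P_{\tau'}$. In this subsection congruences are modulo $\p^{l'}$.

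Take $h\in G_r$ and put $c=h^{-1}e_1$. For $k\in K_l$ we have $\varphi(hk)=\varphi(h)\,\psi_{c\,{}^te_n}(k)^{-1}$. Suppose that the sum of $B_X\overline{B'_{X'}}\varphi$ over the coset $hK_l$ is non-zero. Then
\begin{equation}\label{eq:rank-one}
 X-X'\equiv c\;{}^te_n .
\end{equation}
Also $B_X(h)\neq0$. As $B_X$ transforms by $\psi$ under $N\cap K_l$ on the left, this gives $hXh^{-1}\in f+\fb(O_{l'})$.

By \eqref{eq:rank-one} we have $X^ke_1\equiv X'^ke_1$ for $k<n$, and $X^ne_1\equiv X'^ne_1+c$. Therefore
$$
 P'(X)e_1\equiv P'(X')e_1+c\equiv c .
$$
Now \eqref{eq:krylov} yields
\begin{equation}\label{eq:stationary}
 h^{-1}\,C(hXh^{-1},e_1)\equiv C(X,c)\equiv P'(X)\,C(X,e_1).
\end{equation}
The matrices $C(hXh^{-1},e_1)$ and $C(X,e_1)$ are unipotent. So only cosets with $\det h^{-1}\equiv\Res(P,P')$ contribute to \eqref{eq:finite-sum}.

It follows that $\varepsilon(\tau,\tau')=0$ unless $\overline P$ and $\overline{P'}$ are coprime. Replacing $\sigma$ by $\sigma\otimes\eta$ multiplies $B_\tau(h)$ by $\eta(\det h)$, which is constant on the cosets of $K_l$. With Theorem \ref{th:constant}, this proves the formula in 2.

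It remains to show that coprimality implies $\varepsilon(\tau,\tau')\neq0$. By Theorem \ref{th:constant}, every $|\varepsilon(\tau,\tau'')|$ with $\tau''\in\Reg_n(r)$ is $0$ or $1$. By \eqref{eq:orthogonality} and \eqref{eq:degree},
$$
 \sum_{\tau''}\dim\tau''\cdot|\varepsilon(\tau,\tau'')|^2=d\,q^{-n}|\overline R^\times| .
$$
The proportion of monic polynomials of degree $n$ over $\F$ which are prime to $\overline P$ is $q^{-n}|\overline R^\times|$. So by \eqref{eq:mass}, the right side is the sum of $\dim\tau''$ over all $\tau''$ whose polynomial is prime to $P$ modulo $\p$. The other $\tau''$ contribute nothing to the left side. Hence $|\varepsilon(\tau,\tau'')|=1$ for each $\tau''$ in this sum, and 1 is proved for $m=n$.

\subsection{}
Let $m=n$ and $r=2l$, and let $\overline P,\overline{P'}$ be coprime. Put $\nu=q^{ln(n-1)/2}$. The matrices $X$ of subsection \ref{subsec:stationary} are the $\nu$ conjugates $u\beta u^{-1}$ with $u\in(N\cap K)/(N\cap K_l)$, and
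$$
 B_{u\beta u^{-1}}(h)=\psi(u)^{-1}B_\beta(hu).
$$
Evaluation at $h=1$ shows that $B_\beta(1)=\nu^{-1}$. Hence $B_\beta(x)=\nu^{-1}\theta(x)$ for $x\in R^\times$. The same statements hold for $B'_{\beta'}$.

The substitution $h\mapsto hu$ shows that all $\nu$ values of $X$ contribute equally to \eqref{eq:finite-sum}. So let $X=\beta$. By \eqref{eq:rank-one}, $X'$ is then a companion matrix, so that $X'\equiv\beta'$. By \eqref{eq:stationary},
$$
 h\in(N\cap K)\,z\,K_l,\qquad z=P'(\beta)^{-1}.
$$
This set consists of $q^{ln^2}/\nu$ cosets of $N_r$.

Put $c=z^{-1}e_1$. The calculation which precedes \eqref{eq:stationary}, made now over $O$, gives
$$
 \beta-\beta'=c\;{}^te_n,\qquad c=z'^{-1}e_1,\quad\text{where } z'=-P(\beta')^{-1}.
$$
In particular $B_\beta\overline{B'_{\beta'}}\varphi$ is constant on the above set. The last coordinate of $c$ is $c_n=\tr\beta-\tr\beta'$, and $\varphi(z)=\psi(c_n)$.

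To evaluate $B'_{\beta'}(z)$, put $u=z'z^{-1}$. Then $ue_1=e_1$ and
$$
 u\beta u^{-1}=z'\beta z'^{-1}=\beta'+e_1\,({}^te_nz'^{-1}).
$$
Call this matrix $Y$. It lies in $f+\fb(O)$, and the first entry of the row ${}^te_nz'^{-1}$ is $c_n$. By \eqref{eq:krylov}, $u=C(Y,e_1)\in N$. Induction on $k$ gives
$$
 Y^ke_1\in e_{k+1}+c_ne_k+\textstyle\sum_{i<k}Oe_i\qquad(1\leq k\leq n-1).
$$
Hence $\psi(u)=\psi((n-1)c_n)$. Since $z=u^{-1}z'$, we obtain
$$
 \overline{B'_{\beta'}(z)}=\nu^{-1}\,\psi((n-1)c_n)\,\theta'(z')^{-1}.
$$
Altogether, the sum in \eqref{eq:finite-sum} is
$$
 \nu\cdot\frac{q^{ln^2}}{\nu}\cdot\nu^{-2}\,\theta(z)\,\theta'(z')^{-1}\psi(nc_n)
 =q^{nr/2}\,\theta(P'(\beta))^{-1}\theta'(-P(\beta'))\,\psi(nc_n).
$$
As $\omega_{\tau'}(-1)=\theta'(-1)$, this proves 3 for $m=n$.

\subsection{}\label{subsec:unequal}
Let $n$ and $m$ be arbitrary, and suppose that $\overline P$ and $\overline{P'}$ are coprime. Divide the monic irreducible polynomials over $\F$ into two disjoint sets $S,S'$, containing the factors of $\overline P$ and $\overline{P'}$ respectively. Do this so that both sets contain polynomials of every sufficiently large degree.

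Let $A$ be the set of pairs $(\sigma_1,P_1)$, where $\sigma_1$ has slopes at most $r-1$ and $P_1$ is a polynomial of $\sigma_1$ whose reduction has all its factors in $S$. By Lemma \ref{lem:product}, $A$ is a commutative semigroup. It has elements of every sufficiently large dimension, because every monic polynomial belongs to some parameter. Define $A'$ from $S'$ in the same way.

Any $a\in A$ and $a'\in A'$ are summands of elements of equal dimension. A summand of a pure representation is pure. So the case $m=n$ shows that the representation $\sigma_1\otimes\sigma_1'^\vee$ attached to $(a,a')$ is pure. This proves the ``if'' part of 1.

Let $D(a,a')$ be the quotient of the two sides of the formula in 2, for a fixed $\eta$, or of the formula in 3. By Lemma \ref{lem:product}, $D$ is multiplicative in each variable, so it extends to the Grothendieck groups of $A$ and $A'$. We know that $D(a,a')=1$ when $a\in A$ and $a'\in A'$ have equal dimension.

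Let $x,x'$ be virtual elements of equal dimension. Choose $b\in A$ and $b'\in A'$ of equal dimension such that $x+b$ and $x'+b'$ are represented by elements of $A$ and $A'$. Then
$$
 1=D(x+kb,x'+kb')=D(x,x')\bigl(D(x,b')D(b,x')\bigr)^k\qquad(k=1,2),
$$
whence $D(x,x')=1$. Now choose virtual elements $y,y'$ of dimension one. For $x,x'$ of dimension zero we have
$$
 D(y,y')=D(x+y,y')=D(y,x'+y')=D(x,x')=1 .
$$
Each Grothendieck group is generated by $y$, or $y'$, together with the elements of dimension zero. So $D$ is trivial, which proves 2 and 3.

Finally suppose that $\sigma\otimes\sigma'^\vee$ is pure, with no assumption on $P$ and $P'$. Choose parameters $\sigma_1,\sigma_1'$ with $n+\dim\sigma_1=m+\dim\sigma'_1$, whose polynomials have distinct irreducible reductions not dividing $\overline{PP'}$. By what has just been proved, $(\sigma\oplus\sigma_1)\otimes(\sigma'\oplus\sigma_1')^\vee$ is pure. The case of equal dimensions shows that $\overline P$ and $\overline{P'}$ are coprime. The proof of Theorem \ref{th:explicit} is complete.

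\subsection{}
For even $r$, the equivalence relation of Theorem \ref{th:classification} can be tested with characters alone.

\begin{cor}\label{cor:characters}
Let $r$ be even and $\sigma_1,\sigma_2\in\mathcal G_n(r)$. Then $\tau_r(\sigma_1)=\tau_r(\sigma_2)$ if and only if
$$
 \varepsilon_r\bigl(\sigma_1\otimes\Ind_{W_E}^{W_F}\chi\bigr)
 =\varepsilon_r\bigl(\sigma_2\otimes\Ind_{W_E}^{W_F}\chi\bigr)
$$
for all finite unramified extensions $E/F$ and all characters $\chi$ of $E^\times$ of conductor at most $r$.
\end{cor}
\begin{proof}
The condition is necessary by Theorem \ref{th:explicit}.

For the converse, let $\sigma'\in\mathcal G_m(r)$ have a polynomial $P'$ with irreducible reduction, where $m>n$. By \cite{Shintani}, every extension of $\tau_r(\sigma')$ to $F^\times GL_m(O)$ induces compactly to an irreducible supercuspidal representation. So $\pi(\sigma')$ is one of these, and it is invariant under twisting by an unramified character of order $m$. Hence $\sigma'^\vee$ is induced from a character of the unramified extension of degree $m$, and the hypothesis applies to it.

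Let $P_i$ be a polynomial of $\sigma_i$ and $\theta_i$ the character of $(\sigma_i,P_i)$. Fix $P'$. As $\sigma'$ varies, $\theta'$ runs over all characters of $O[\beta']^\times$ with a prescribed restriction to $1+\varpi^lO[\beta']$. By part 3 of Theorem \ref{th:explicit}, the number $\theta'(P_1(\beta')P_2(\beta')^{-1})$ does not depend on $\theta'$. Therefore $P_1(\beta')\equiv P_2(\beta')$ modulo $\p^l$. As $m>n$, this means that $P_1\equiv P_2\pmod{\p^l}$.

So we may take $P_1=P_2=P$. The same formula then gives $\theta_1(P'(\beta))=\theta_2(P'(\beta))$ for all $P'$ as above. By Dirichlet's theorem for $\F[t]$, every unit of $\overline R$ is the class of a monic irreducible polynomial of degree greater than $n$. A lift of this polynomial can be changed by $\varpi$ times any polynomial of degree less than $n$. So every element of $R^\times$ is of the form $P'(\beta)$, and $\theta_1=\theta_2$.
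\end{proof}

\begin{rem}\rm
For odd $r\geq3$, Theorems \ref{th:branching}, \ref{th:constant} and \ref{th:classification} hold in full, as do parts 1 and 2 of Theorem \ref{th:explicit}. We have not evaluated \eqref{eq:finite-sum} in closed form in this case. The stationary set is then a coset of $K_{l'}$ rather than of $K_l$, and the remaining sum involves the Heisenberg and Weil representations studied in \cite{Takase}.
\end{rem}

\end{document}
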